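\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Hurwitzian powers of $e$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real numbers whose regular continued fraction is Hurwitzian, that is, has quasi-polynomial partial quotients. We prove that, for a nonzero rational $r$, the number $e^r$ is Hurwitzian only in the classical case $2/r\in\Z$. In particular $e^3$ is not Hurwitzian, and no infinite subsequence of its convergents has P-recursive numerators and denominators. We also determine the Hurwitzian values of the tangent and of Bessel quotients. These results follow from a rigidity theorem: the value of a continued fraction built from Cohn's standard form determines a twisted conjugacy class in $\GL_2(\Q[h])$.
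\end{abstract}

\section{Introduction}

Euler's expansion $e=[2;1,2,1,1,4,1,1,6,\dots]$ is the prototype of a \emph{Hurwitzian} continued fraction, one whose partial quotients eventually run through the values of finitely many polynomials in turn. The general theory is due to Hurwitz \cite{Hu}; see also \cite{Pe}. Euler, Sundman and Hurwitz found such expansions for all the numbers $e^{2/m}$ with $m\in\Z\setminus\{0\}$, and Lambert's continued fraction gives one for $\tan(1/m)$. Lehmer \cite{Le} evaluated the fractions built from one arithmetic progression in terms of Bessel functions. Further families appear in \cite{He,Mc}.

The other rational powers of $e$ look quite different. The expansion
\[
e^3=[20;11,1,2,4,3,1,5,1,2,16,1,1,16,\dots]
\]
shows no pattern, and no formula is known for the partial quotients of $e^r$ when $2/r\notin\Z$ \cite{Ma}. Roy \cite{Ro} proposed a heuristic explanation: the numbers $2/m$ are the only nonzero rationals at which the exponential series converges in no $\Q_p$. He also proved an adelic approximation theorem for $e^3$ and examined its convergents numerically up to denominator $10^{500000}$. However, a computation cannot exclude a long period or preperiod. The classical approximations to $e^3$ do not exclude one directly either, because their error estimate misses Legendre's criterion by an exponential factor. To our knowledge, it had not been proved for any rational $r\ne0$ that $e^r$ is not Hurwitzian.

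In this paper we decide the question for every $r$. The starting idea comes from Lie theory. Grantcharov, Nguyen and Zhao \cite{GNZ} describe a family of $\mathfrak{sl}(2)$-modules by the classes of $\GL_2(\C[h])$ under the twisted conjugation
\[
K(h)\longmapsto P(h)^{-1}K(h)P(h+1).
\]
Using Cohn's standard form \cite{Co}, they represent the class of each simple module by a product of elementary factors, unique up to shifting and rescaling. These factors are the matrices of a continued fraction. Over $\Q$ such a class therefore has a numerical value, and we show that the value remembers the class.

The link is provided by $G$-functions. If two such fractions have the same value and run at the same speed, then the factorial growth cancels in the determinants formed from their convergents. These determinants are then the coefficients of $G$-functions, and the regularity theorem of Chudnovsky and Katz forces them to come from a twisted conjugacy. The use of this theorem to constrain P-recursive sequences goes back to Andr\'e \cite{An}; see also \cite{Ga}. That formulas for the same constant are often related by twisted conjugacy over $\Q(h)$ was observed experimentally in \cite{Ra}. Our results are as follows.

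\smallskip
\noindent{\bf (1) The value determines the fraction.}
Call a continued fraction
\[
x=u_1+\cfrac{b_1}{u_2+\cfrac{b_2}{u_3+\cdots}}
\]
\emph{standard} if $(b_n)$ is a periodic sequence in $\Q^*$ and $(u_n)$ runs through the values of finitely many nonconstant polynomials of $\Q[h]$ in turn. No integrality is assumed. We prove that $x$ is neither rational nor quadratic. We also prove that two such values lie in the same $\GL_2(\Q)$-orbit if and only if the two sequences $u_nu_{n+1}/b_n$ have a common tail (Theorem~\ref{serret}).

\smallskip
\noindent{\bf (2) Criteria for Hurwitzian numbers.}
The value of a standard fraction is Hurwitzian if and only if the partial products of its matrices, scaled to be primitive and integral, have bounded determinant (Theorem~\ref{criterion}). Moreover, an irrational number is Hurwitzian as soon as some infinite subsequence of its convergents has P-recursive numerators and denominators (Theorem~\ref{precursive}). The closest earlier result we know is that of Lenstra and Shallit \cite{LS}: the full sequence of denominators satisfies a recurrence with constant coefficients only for quadratic irrationals.

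\smallskip
\noindent{\bf (3) Exponential, Bessel and Kummer values.}
For $r\in\Q^*$ we obtain (Corollary~\ref{main})
\[
e^r\text{ is Hurwitzian}\iff 2/r\in\Z,\qquad
\tan r\text{ is Hurwitzian}\iff 1/r\in\Z .
\]
This is a special case of a complete answer for Bessel quotients with rational parameters (Theorem~\ref{bessel}). For $0<a<c$ rational with $c-2a\notin\Z$, the logarithmic derivative of ${}_1F_1(a;c;z)$ takes no Hurwitzian value on $\Q^*$ (Theorem~\ref{kummer}).

\smallskip
Our method does not decide whether the partial quotients of $e^3$ are bounded, nor whether every nonquadratic Hurwitzian number is transcendental.

Section~\ref{sec:prelim} sets up standard fractions and recalls the theorem on $G$-functions that we need. The rigidity theorem is proved in Section~\ref{sec:rigid} and the two criteria in Section~\ref{sec:crit}. Section~\ref{sec:constants} treats the classical constants.

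\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
The letter $h$ is an indeterminate. For a nonzero element of $\Q(h)$ or $\Q((h^{-1}))$, $\deg$ is the exponent of the leading term. Invertible $2\times2$ matrices act on the projective line by M\"obius transformations. We write $\adj Y$ for the adjugate of $Y$ and $\|Y\|$ for the largest absolute value of an entry, and we put
\[
E(u,b)=\begin{pmatrix}u&b\\1&0\end{pmatrix},\qquad
U(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix}.
\]
The letter $C$ denotes a constant greater than $1$, independent of $n$, which may change from line to line.

A sequence $(a_n)$ is \emph{exponentially bounded} if $|a_n|\le C^{n+1}$. It is \emph{quasi-polynomial} if, for some $k$, each map $n\mapsto a_{kn+i}$ agrees with a polynomial for large $n$. It is \emph{P-recursive} if for large $n$ it satisfies a nontrivial linear recurrence with coefficients in $\Q[n]$. P-recursive sequences are closed under shifts, sums, products and passage to arithmetic progressions, and their generating series satisfy linear differential equations over $\Q(t)$ \cite[\S6.4]{St}.

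For $Y\in\GL_2(\Q)$, let $Z$ be an integral scalar multiple of $Y$ with coprime entries, and set $\Delta(Y)=|\det Z|$. Then $\Delta=1$ on $\GL_2(\Z)$, and
\[
\Delta(YY')\le\Delta(Y)\Delta(Y'),\qquad \Delta(Y^{-1})=\Delta(cY)=\Delta(Y)\quad(c\in\Q^*).
\]
The function $\Delta$ is bounded on any set of matrices with bounded denominators and bounded determinants. In particular, $\Delta(P(n))$ is bounded for $P\in\GL_2(\Q[h])$ and $n\in\Z$.

\subsection{Hurwitzian numbers}
An irrational number $\xi=[a_0;a_1,\dots]$ is \emph{Hurwitzian} if $(a_m)$ is quasi-polynomial. Real quadratic irrationals are included. The \emph{convergent matrices} of $\xi$ are
\[
A_m=E(a_0,1)\cdots E(a_m,1)=\begin{pmatrix}p_m&p_{m-1}\\q_m&q_{m-1}\end{pmatrix}.
\]
Two irrational numbers are \emph{equivalent} if they lie in the same $\GL_2(\Q)$-orbit.

\begin{lemma}\label{classical}
Let $\xi$ be irrational.
\begin{enumerate}
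\item[(i)] {\rm(\cite{Hu})} If $\xi$ is Hurwitzian, so is every number equivalent to $\xi$.
\item[(ii)] {\rm(\cite[Theorem 172]{HW})} If $B\in\GL_2(\Z)$ has bottom row $(q,q')$ with $q>q'>0$, and $B^{-1}\xi>1$, then $B$ is a convergent matrix of $\xi$.
\end{enumerate}
\end{lemma}

\subsection{$\sigma^{-1}$-similarity and standard fractions}
Following \cite{GNZ}, we call $K,L\in\GL_2(\Q[h])$ \emph{$\sigma^{-1}$-similar} if $L(h)=P(h)^{-1}K(h)P(h+1)$ for some $P\in\GL_2(\Q[h])$. With $K^{[n]}=K(0)K(1)\cdots K(n-1)$, this relation gives
\begin{equation}\label{cocycle}
L^{[n]}=P(0)^{-1}K^{[n]}P(n).
\end{equation}

\begin{definition}
A \emph{standard fraction} of period $k$ is a pair of sequences
\[
u_{kn+i}=f_i(n),\qquad b_{kn+i}=\beta_i\qquad(n\ge0,\ 1\le i\le k),
\]
where $f_i\in\Q[h]\setminus\Q$ and $\beta_i\in\Q^*$. Its \emph{matrix} is $K=E(f_1,\beta_1)\cdots E(f_k,\beta_k)$. Its \emph{degree} is $d=\sum_i\deg f_i$, and its \emph{invariants} are $w_n=u_nu_{n+1}/b_n$. We put
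\[
R_n=E(u_1,b_1)\cdots E(u_n,b_n)=\begin{pmatrix}N_n&b_nN_{n-1}\\Q_n&b_nQ_{n-1}\end{pmatrix}.
\]
\end{definition}

Thus $R_{kn}=K^{[n]}$, and $N_n/Q_n$ is the $n$th approximant of the fraction displayed in the introduction. The same fraction also has period $mk$, and its degree is then $md$. Data attached to a second fraction will carry a prime.

The next two statements are versions over $\Q$ of the normal form and the isomorphism criterion in \cite[\S3 and \S4.2]{GNZ}. We include proofs because the ground field matters here.

\begin{lemma}\label{normalform}
Every $L\in\GL_2(\Q[h])$ is $\sigma^{-1}$-similar to a constant matrix, to an upper triangular matrix, or to $cK$, where $c\in\Q^*$ and $K$ is the matrix of a standard fraction.
\end{lemma}

\begin{proof}
By the Euclidean algorithm, $\GL_2(\Q[h])$ is generated by $\GL_2(\Q)$ and the matrices $U(f)$. A product $A(h)B(h)$ is $\sigma^{-1}$-similar to $B(h)A(h+1)$; we call this move, and its inverse, a rotation. Suppose that the class of $L$ contains no constant matrix. Then it contains a product $U(f_1)C_1\cdots U(f_k)C_k$ with $C_i\in\GL_2(\Q)$ and $k\ge1$. Choose $k$ minimal. Then no $f_i$ is constant.

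Suppose that some $C_i$ is upper triangular. If $k=1$, the product is upper triangular. If $k\ge2$, rotate so that $i=1$. Then $U(f_1)C_1U(f_2)=U(f)C_1$ for some $f$, which contradicts minimality.

Otherwise $C_i=c_iU(s_i)E(0,\beta_i)U(t_i)$ with $c_i,\beta_i\in\Q^*$ and $s_i,t_i\in\Q$, for every $i$. Rotate $U(t_k)$ to the front and use $U(f)E(0,\beta)=E(f,\beta)$.
\end{proof}

\begin{proposition}\label{tails}
Let $K,K'$ be the matrices of two standard fractions. Suppose that $P(h)K'(h)=cK(h)P(h+1)$ with $P\in\GL_2(\Q[h])$ and $c\in\Q^*$. Then there is $j\in\Z$ such that $w'_i=w_{i+j}$ for all large $i$.
\end{proposition}

\begin{proof}
Put $u_{kn+i}(h)=f_i(h+n)$, and define $R_i(h)$, $N_i(h)$, $Q_i(h)$ from these polynomials. Setting $h=0$ recovers the original fraction. In this proof we work with the polynomials, and we write $v_i=(N_i,Q_i)\tp$. We have
\begin{equation}\label{threeterm}
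v_{i+1}=u_{i+1}v_i+b_iv_{i-1},\qquad \det(v_i,v_{i+1})\in\Q^*,\qquad Q_0=0,\ Q_1=1 .
\end{equation}
Hence $\deg Q_i$ increases strictly, and $N_i/Q_i$ converges to some $X\in\Q((h^{-1}))$ with $\deg(N_i-XQ_i)=-\deg Q_{i+1}$.

We recall Legendre's criterion in this setting. Let $p,q$ be coprime polynomials with $q\ne0$ and $\deg(p-Xq)<-\deg q$. Choose $i$ with $\deg Q_i\le\deg q<\deg Q_{i+1}$. The polynomial $pQ_i-qN_i=Q_i(p-Xq)-q(N_i-XQ_i)$ has negative degree, so it vanishes. Therefore $(p,q)\tp\in\Q^*v_i$.

Iterating the hypothesis gives $P(h)R'_{k'n}(h)=c^nR_{kn}(h)P(h+n)$. Multiply on the left by $(1,-X)$. The right side tends to $0$ in $\Q((h^{-1}))$ as $n\to\infty$. Dividing the first entry by $Q'_{k'n}$, we get $(1,-X)P(X',1)\tp=0$. It follows that $\mu=P_{21}X'+P_{22}$ is nonzero and that $(1,-X)P=\mu^{-1}(\det P)(1,-X')$.

The entries of $(p,q)\tp=Pv'_i$ are coprime. For large $i$ they satisfy
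\[
\deg q=\deg\mu+\deg Q'_i,\qquad \deg(p-Xq)=-\deg\mu-\deg Q'_{i+1}.
\]
By Legendre's criterion, $Pv'_i=\rho_iv_{m(i)}$ for some $\rho_i\in\Q^*$ and some index $m(i)$. The same two formulas give $\deg Q_{m(i)+1}=\deg Q_{m(i+1)}$. So $m(i)=i+j$ for a fixed $j$ and all large $i$. Comparing the recurrences \eqref{threeterm} of the two fractions, we find
\[
u_{i+j+1}=u'_{i+1}\rho_i/\rho_{i+1},\qquad b_{i+j}=b'_i\rho_{i-1}/\rho_{i+1}.
\]
Hence $u_{i+j}u_{i+j+1}/b_{i+j}=u'_iu'_{i+1}/b'_i$. Now set $h=0$.
\end{proof}

\subsection{Coefficients of $G$-functions}
The deep input of the paper is the following theorem.

\begin{theorem}[\cite{CC}, \cite{Ka}; see {\cite[\S3]{An}}]\label{CK}
Let $F=\sum a_nt^n\in\Q[[t]]$ satisfy a nontrivial linear differential equation over $\Q(t)$. Suppose that both $a_n$ and the least common denominator of $a_0,\dots,a_n$ are exponentially bounded. Then a differential operator of minimal order annihilating $F$ has only regular singularities.
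\end{theorem}

\begin{lemma}\label{poincare}
Let $(a_n)$ be an exponentially bounded P-recursive sequence such that $D^{n+1}a_n\in\Z$ for some integer $D\ge1$. Then $(a_n)$ satisfies a linear recurrence with coefficients in $\Q[n]$ such that every sequence satisfying it for large $n$ is exponentially bounded.
\end{lemma}

\begin{proof}
We may assume that $F=\sum a_nt^n$ is nonzero. By Theorem~\ref{CK}, its minimal operator is at worst regular singular at $t=0$. After multiplication by a rational function, it therefore takes the form $\sum_{i=0}^st^i\phi_i(t\frac{d}{dt})$, where $\phi_i$ are polynomials, $\phi_0\ne0$, and $\deg\phi_i\le\deg\phi_0$. This gives the recurrence $\sum_i\phi_i(n-i)a_{n-i}=0$. The ratios $\phi_i(n-i)/\phi_0(n)$ are bounded for large $n$, and the claim follows.
\end{proof}

\section{Approximation systems}\label{sec:rigid}

This section shows that a real number has essentially at most one second-order recurrence producing approximations of a certain quality.

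\subsection{Definition and examples}

\begin{definition}\label{system}
Let $d\ge1$ be an integer. An \emph{approximation system of weight $d$} for $\xi\in\R$ is a sequence $(Y_n)_{n\ge0}$ in $\GL_2(\Q)$ with the following properties.
\begin{enumerate}
\item[(a)] There is $K\in\GL_2(\Q(h))$, the \emph{matrix} of the system, such that $Y_{n+1}=Y_nK(n)$ for large $n$.
\item[(b)] There is an integer $D\ge1$ such that $D^{n+1}Y_n$ is integral for all $n$.
\item[(c)] $\|Y_n\|\le C^{n+1}n!^{\,d}$ and $\|(1,-\xi)Y_n\|\le C^{n+1}n!^{-d}$.
\end{enumerate}
\end{definition}

The number $\xi$ is then irrational, since otherwise (b) and (c) would give $(1,-\xi)Y_n=0$ for large $n$. For $\gamma\in\GL_2(\Q)$, the sequence $(\gamma Y_n)$ is a system of weight $d$ for $\gamma\xi$. For $m\ge1$, the sequence $(Y_{mn})$ is a system of weight $md$ for $\xi$, with matrix $K(mh)K(mh+1)\cdots K(mh+m-1)$.

\begin{example}\label{hurwitzsystem}
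Let $\xi$ be Hurwitzian and not quadratic, say $a_{m+kn+i}=f_i(n)$ for $n\ge0$ and $1\le i\le k$. Then $d=\sum\deg f_i\ge1$, and $q_{m+kn}$ lies between $C^{-n-1}n!^{\,d}$ and $C^{n+1}n!^{\,d}$. Since $\|(1,-\xi)A_l\|\le1/q_l$, the matrices $A_{m+kn}\in\GL_2(\Z)$ form a system of weight $d$ for $\xi$. Its matrix $E(f_1,1)\cdots E(f_k,1)$ lies in $\GL_2(\Q[h])$.
\end{example}

\begin{lemma}\label{value}
A standard fraction of period $k$ and degree $d$ converges to an irrational number $x$, and $(R_{kn})$ is an approximation system of weight $d$ for $x$. Moreover, as $n\to\infty$,
\[
R_n^{-1}x\sim u_{n+1},\qquad Q_n/Q_{n-1}\sim u_n,\qquad R_n^{-1}\infty\sim-b_n/u_n .
\]
\end{lemma}

\begin{proof}
For large $n$ we have $|u_{n+1}|\ge|b_n|+1$. By the \'Sleszy\'nski--Pringsheim theorem \cite{Pe}, the tails $x_n=u_{n+1}+b_{n+1}/(u_{n+2}+\cdots)$ converge for large $n$, and $|x_n-u_{n+1}|\le1$. So the fraction converges to a point $x=R_nx_n$ of $\R\cup\{\infty\}$.

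Let $\ell$ be a nonzero row vector vanishing on the line that represents $x$. Then $\ell R_n=\varepsilon_n(1,-x_n)$, and the relation $x_n=u_{n+1}+b_{n+1}/x_{n+1}$ gives $\varepsilon_{n+1}=-b_{n+1}\varepsilon_n/x_{n+1}$. Hence $\|\ell R_{kn}\|\le C^{n+1}n!^{-d}$. Property (b) and the first bound in (c) hold because $K$ is a polynomial matrix of degree $d$. As above, $\ell$ cannot be chosen rational. So $x$ is finite and irrational.

The numbers $y_n=Q_nx_n+b_nQ_{n-1}$ are nonzero because $x\neq\infty$. They satisfy $y_{n+1}=x_{n+1}y_n$ and $Q_{n+1}=y_n+(u_{n+1}-x_n)Q_n$. Thus $s_n=Q_n/y_{n-1}$ satisfies $s_{n+1}=1+(u_{n+1}-x_n)s_n/x_n$, and so $s_n\to1$. Therefore $Q_n/Q_{n-1}\sim x_{n-1}\sim u_n$. Finally, $R_n^{-1}\infty=-b_nQ_{n-1}/Q_n$.
\end{proof}

\subsection{The rigidity theorem}
Fix two approximation systems $(Y_n)$ and $(Y'_n)$ of the same weight $d$ for the same number $\xi$, with matrices $K$ and $K'$. Put $\theta=(\xi,1)\tp$ and
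\[
\mathcal F=\{g\in\Mat_2(\Q)\mid\det(\theta,g\theta)=0\},\qquad M_n(g)=\adj(Y_n)\,g\,Y'_n .
\]
If $\xi$ is not quadratic, $\mathcal F$ consists of the scalar matrices. If $\xi$ is quadratic, the traceless elements of $\mathcal F$ form a line, spanned by an invertible matrix.

\begin{lemma}\label{growth}
For $g\in\Mat_2(\Q)$, the sequence $\|M_n(g)\|$ is exponentially bounded if and only if $g\in\mathcal F$.
\end{lemma}

\begin{proof}
Up to sign, the entries of $M_n(g)$ are the numbers $\det(y,gy')$, where $y$ is a column of $Y_n$ and $y'$ is a column of $Y'_n$. Write $y=q\theta+(\varepsilon,0)\tp$ and $y'=q'\theta+(\varepsilon',0)\tp$. By (c),
\[
\det(y,gy')=qq'\det(\theta,g\theta)+O(C^n).
\]
This proves the ``if'' part. By (b) we have $|\det Y_n|\ge D^{-2n-2}$. Together with (c), this shows that some column of $Y_n$ has $|q|\ge C^{-n-1}n!^{\,d}$. The same holds for $Y'_n$, which proves the ``only if'' part.
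\end{proof}

\begin{proposition}\label{key}
Assume one of the following.
\begin{enumerate}
\item[(i)] $\xi$ is not quadratic, and $g$ is the identity matrix.
\item[(ii)] $\xi$ is quadratic, $Y'_n=Y_n$, and $g\in\mathcal F$ is nonzero and traceless.
\end{enumerate}
Then there exist $P\in\GL_2(\Q(h))$, $\rho\in\Q(h)^*$ and $c_n\in\Q^*$ such that, for large $n$,
\[
Y_n^{-1}gY'_n=c_nP(n),\qquad c_{n+1}=\rho(n)c_n,
\]
and $P(h)K'(h)=\rho(h)K(h)P(h+1)$.
\end{proposition}

\begin{proof}
For every $g'\in\Mat_2(\Q)$ and all large $n$,
\begin{equation}\label{step}
M_{n+1}(g')=\adj K(n)\,M_n(g')\,K'(n).
\end{equation}
For a $\Q(h)$-linear form $\lambda$ on $\Mat_2(\Q(h))$, let $\lambda_n$ be its specialization at $h=n$. Let $\mathcal R$ be the $\Q(h)$-space of forms such that $\lambda_n(M_n(g))=0$ for all large $n$. Fix a basis of $\mathcal R$, say of size $r$, and let $S_n\subset\Mat_2(\Q)$ be the common kernel of its specialization at $n$. For large $n$ we have $\dim S_n=4-r$ and $M_n(g)\in S_n$.

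Take $\lambda\in\mathcal R$ and let $\lambda^+$ be obtained from it by the substitution $h\mapsto h+1$ in the coefficients. By \eqref{step}, the form $X\mapsto\lambda^+(\adj K\cdot X\cdot K')$ also lies in $\mathcal R$, so it is a $\Q(h)$-linear combination of the basis. Hence, for $n\ge n_0$ with $n_0$ large enough, the map $X\mapsto\adj K(n)XK'(n)$ sends $S_n$ into $S_{n+1}$. Set
\[
\mathcal G=\{g'\in\Mat_2(\Q)\mid M_{n_0}(g')\in S_{n_0}\}.
\]
This space contains $g$ and has dimension $4-r$. If $g'\in\mathcal G$, then $M_n(g')\in S_n$ for all $n\ge n_0$. So $M_n(g')$ satisfies each relation of $\mathcal R$ for large $n$.

We claim that $\mathcal G\subset\mathcal F$. Let $a_n$ be an entry of $M_n(g)$. By \eqref{step}, each shift $a_{n+i}$ with $i\ge0$ is a linear combination of the four entries of $M_n(g)$, with coefficients that are rational functions of $n$ depending only on $K$ and $K'$. In particular $(a_n)$ is P-recursive. By (b) and Lemma~\ref{growth}, it satisfies the hypotheses of Lemma~\ref{poincare}. The recurrence given by that lemma, rewritten by means of \eqref{step}, is an element of $\mathcal R$. For $g'\in\mathcal G$, the corresponding entry of $M_n(g')$ therefore satisfies the same recurrence for large $n$, and so it is exponentially bounded. This applies to all four entries, and Lemma~\ref{growth} gives $g'\in\mathcal F$.

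In case (i) it follows that $\mathcal G=\Q g$. In case (ii) we have $\tr M_n(g')=\det Y_n\cdot\tr g'$. So the trace belongs to $\mathcal R$, all elements of $\mathcal G$ are traceless, and again $\mathcal G=\Q g$. Thus $r=3$, and the common kernel of $\mathcal R$ is spanned by a single matrix $P(h)$. For large $n$, the invertible matrix $Y_n^{-1}gY'_n$ is a multiple $c_nP(n)$. Then $c_nP(n)K'(n)=c_{n+1}K(n)P(n+1)$, which gives the remaining assertions.
\end{proof}

\begin{theorem}\label{rigidity}
Let $(Y_n)$ and $(Y'_n)$ be approximation systems of the same weight for $\xi$, with matrices $K$ and $K'$.
\begin{enumerate}
\item[(i)] The number $\xi$ is not quadratic.
\item[(ii)] There exist $P\in\GL_2(\Q(h))$, $\rho\in\Q(h)^*$ and $c_n\in\Q^*$ such that $Y'_n=c_nY_nP(n)$ for large $n$ and
\[
P(h)K'(h)=\rho(h)K(h)P(h+1).
\]
\item[(iii)] If $K,K'\in\GL_2(\Q[h])$, one can take $P\in\GL_2(\Q[h])$ and $\rho\in\Q^*$.
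\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\xi$ is quadratic, and apply case (ii) of Proposition~\ref{key} to $(Y_n)$. Taking determinants gives $\det P(h)/\det P(h+1)=\rho^2$. The points at which $\det P$ has odd order thus form a finite set stable under translation by $1$, so there are none. Hence $\det P$ is a constant times a square. After dividing $P$ by a rational function, we may assume that $\det P$ is constant. Then $\rho=\pm1$, and after a further constant rescaling $Y_n^{-1}gY_n=P(n)$ for all large even $n$.

Since $g\in\mathcal F$, we have $(1,-\xi)g=\mu(1,-\xi)$ for some nonzero $\mu\in\Q(\xi)$. The eigenvalues of $P(h)$ are $\pm\mu$. Let $\pi(h)$ be a left eigenvector for $\mu$ with entries in $\Q(\xi)(h)$. For large even $n$ we then have
\[
(1,-\xi)Y_n=t_n\pi(n),\qquad t_n\in\Q(\xi)^* .
\]
By (a), $t_{n+2}/t_n=\tau(n)$ for some $\tau\in\Q(\xi)(h)$. By (c), $\deg\tau<0$. The conjugate of $\tau$ has the same degree. So the conjugate row $(1,-\bar\xi)Y_n$ also decays faster than any exponential along even $n$. Then so does $Y_n$, which contradicts (b). This proves (i), and (ii) follows from case (i) of Proposition~\ref{key}.

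For (iii), rescale $P$ so that its entries are coprime polynomials. The entries of $P(h)K'(h)$ are then coprime, and so are those of $K(h)P(h+1)$. Hence $\rho$ is constant. It follows that $\det P(h+1)$ is a constant multiple of $\det P(h)$, so the polynomial $\det P$ is constant.
\end{proof}

\subsection{Equivalence of standard fractions}
The next theorem is an analogue of Serret's theorem on regular continued fractions with a common tail.

\begin{theorem}\label{serret}
The value of a standard fraction is neither rational nor quadratic. Two standard fractions have equivalent values if and only if there is $j\in\Z$ such that $w'_n=w_{n+j}$ for all large $n$.
\end{theorem}

\begin{proof}
The first claim follows from Lemma~\ref{value} and Theorem~\ref{rigidity}(i). For large $n$ the tails satisfy
\[
\frac{x_n}{u_{n+1}}=1+\cfrac{w_{n+1}^{-1}}{1+\cfrac{w_{n+2}^{-1}}{1+\cdots}},
\]
which proves the ``if'' part. Conversely, let $x=\gamma x'$ with $\gamma\in\GL_2(\Q)$. Replace the periods by multiples so that the two degrees agree. Then $(R_{kn})$ and $(\gamma R'_{k'n})$ are systems of the same weight for $x$. Apply Theorem~\ref{rigidity}(iii) and Proposition~\ref{tails}.
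\end{proof}

\begin{corollary}
For $f\in\Q[h]\setminus\Q$ let $x_f=f(0)+1/(f(1)+1/(f(2)+\cdots))$. The numbers $1,x_f,x_g,x_fx_g$ are linearly dependent over $\Q$ if and only if $g(h)=\pm f(h+j)$ for some $j\in\Z$.
\end{corollary}

\begin{proof}
Since $x_f$ and $x_g$ are irrational, linear dependence means that they are equivalent. By Theorem~\ref{serret}, this holds exactly when $\rho(h)=g(h)/f(h+j)$ satisfies $\rho(h)\rho(h+1)=1$ for some $j$. Such a rational function has period $2$, so it equals $\pm1$.
\end{proof}

\section{Criteria for Hurwitzian numbers}\label{sec:crit}

\subsection{Bounded determinants}
The ``only if'' part of the next theorem is where rigidity is used. The ``if'' part is a finite-state argument of the kind used by Hurwitz for Lemma~\ref{classical}(i).

\begin{theorem}\label{criterion}
The value $x$ of a standard fraction is Hurwitzian if and only if the sequence $\Delta(R_n)$ is bounded.
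\end{theorem}

\begin{proof}
Write $E_n=E(u_n,b_n)$. Since $\Delta(E_n)$ is bounded, it is enough to bound $\Delta(R_n)$ along an arithmetic progression.

Suppose that $x$ is Hurwitzian. It is not quadratic, by Theorem~\ref{serret}. Example~\ref{hurwitzsystem} gives a system $(B_n)$ in $\GL_2(\Z)$ for $x$, of some weight $d'$. The systems $(B_{dn})$ and $(R_{kd'n})$ both have weight $dd'$. By Theorem~\ref{rigidity}(iii), $R_{kd'n}=c_nB_{dn}P(n)$ for large $n$, with $P\in\GL_2(\Q[h])$. Hence $\Delta(R_{kd'n})=\Delta(P(n))$ is bounded.

Conversely, suppose that $\Delta(R_n)\le\Delta_0$ for an integer $\Delta_0$. By the Hermite normal form, there is a unique factorization
\[
R_n=c_nB_nH_n,\qquad c_n\in\Q_{>0},\quad B_n\in\GL_2(\Z),\quad H_n=\begin{pmatrix}\alpha_n&\eta_n\\0&\delta_n\end{pmatrix},
\]
where $\alpha_n,\eta_n,\delta_n$ are coprime integers with $\alpha_n>0$ and $0\le\eta_n<\delta_n$. Here $\alpha_n\delta_n\le\Delta_0$, so $H_n$ takes finitely many values.

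\smallskip\noindent{\bf Step 1: $H_n$ and $c_{n+1}/c_n$ are eventually periodic.}
The coset $\GL_2(\Z)H_nE_{n+1}$ determines both $H_{n+1}$ and $c_{n+1}/c_n$. We have $E(u+t,b)=U(t)E(u,b)$ and $H_nU(t)=U(t\alpha_n/\delta_n)H_n$. So this coset depends only on $H_n$, on $b_{n+1}$, and on $u_{n+1}$ modulo $\Delta_0!\,\Z$. The last two data are periodic in $n$, which proves the claim.

\smallskip\noindent{\bf Step 2: passing to convergent matrices.}
We have $B_n^{-1}x=H_n(R_n^{-1}x)$ and $B_n^{-1}\infty=H_n(R_n^{-1}\infty)$. Restrict $n$ to a residue class on which $H_n$ is eventually constant, modulo a multiple of $k$. By Lemma~\ref{value}, $B_n^{-1}x$ tends to $+\infty$ or to $-\infty$, and $B_n^{-1}\infty$ tends to $\eta_n/\delta_n$ strictly from one side. Hence there is an eventually periodic sequence of matrices $T_n=\left(\begin{smallmatrix}\pm1&\tau_n\\0&1\end{smallmatrix}\right)$, with $\tau_n\in\Z$, such that for large $n$
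\[
T_nB_n^{-1}x>1,\qquad -1<T_nB_n^{-1}\infty<0 .
\]
By Lemma~\ref{classical}(ii), $\pm B_nT_n^{-1}$ is a convergent matrix $A_{m(n)}$ of $x$. Its lower left entry is $|Q_n|/(c_n\alpha_n)$. Since $|Q_{n+1}/Q_n|\to\infty$, we have $m(n+1)>m(n)$ for large $n$.

\smallskip\noindent{\bf Step 3: the partial quotients.}
Put $W_n=E(a_{m(n)+2},1)\cdots E(a_{m(n+1)},1)$, a possibly empty product. Then
\[
E(a_{m(n)+1},1)\,W_n=A_{m(n)}^{-1}A_{m(n+1)}=\pm\frac{c_n}{c_{n+1}}\,T_nH_nE_{n+1}H_{n+1}^{-1}T_{n+1}^{-1}.
\]
All the matrices $T$ and $H$ are upper triangular, so the bottom row of the right side does not involve $u_{n+1}$. The sign is fixed by the positivity of the lower left entry. Hence the right side is quasi-polynomial, and its bottom row and determinant are eventually periodic.

That bottom row is the top row of $W_n$. The top row and the determinant of $W_n$ determine the word $(a_{m(n)+2},\dots,a_{m(n+1)})$. Indeed, for a nonempty word the ratio of the two entries is the continued fraction of the reversed word, and the determinant gives the parity of its length. So this word is eventually periodic in $n$, and $a_{m(n)+1}$ is quasi-polynomial. Therefore $x$ is Hurwitzian.
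\end{proof}

\subsection{P-recursive convergents}
The convergents of a Hurwitzian number have P-recursive numerators and denominators. We now prove a strong converse.

\begin{theorem}\label{precursive}
Let $\xi$ be irrational. Let $v_n=(p_n,q_n)\tp$ be a sequence such that $p_n/q_n$ is a convergent of $\xi$ in lowest terms and $0<q_n<q_{n+1}$. If $(p_n)$ and $(q_n)$ are P-recursive, then $\xi$ is Hurwitzian.
\end{theorem}

\begin{proof}
For $j\ge1$ put $\delta_j(n)=\det(v_n,v_{n+j})$. This is a nonzero integer.

\smallskip\noindent{\bf Step 1: the $\delta_j$ may be assumed to be polynomials.}
Since $(q_n)$ is increasing and P-recursive, $q_{n+1}/q_n$ grows at most polynomially. So does $|\delta_j(n)|\le q_{n+j}/q_n+1$. The series $\sum_n\delta_j(n)t^n$ thus has integer coefficients and radius of convergence $1$. It has finitely many singularities because $\delta_j$ is P-recursive. By the P\'olya--Carlson theorem \cite{Ca} it is rational, and by Fatou's lemma and Kronecker's theorem its poles are roots of unity. Hence $\delta_j$ is quasi-polynomial.

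Let $m$ be a common quasi-period of $\delta_1$ and $\delta_2$. The identity
\[
\delta_1(n)v_{n+2}=\delta_2(n)v_{n+1}-\delta_1(n+1)v_n
\]
shows that each $\delta_{mj}(mn)$ is eventually a rational function of $n$. Being quasi-polynomial, it is eventually a polynomial. Replacing $v_n$ by $v_{mn}$, we may assume that each $\delta_j(n)$ agrees for large $n$ with a polynomial $\delta_j\in\Q[h]$.

\smallskip\noindent{\bf Step 2: the $\delta_j$ generate the unit ideal.}
Suppose that a nonconstant irreducible $f\in\Z[h]$ divides all of them in $\Q[h]$. Fix $j\ge1$. For infinitely many primes $p$ there are arbitrarily large $n$ with $p\mid f(n)$. If $p$ is large, it then divides $\delta_j(n)$ and $\delta_{j+1}(n)$. Since $v_n\not\equiv0\pmod p$, both $v_{n+j}$ and $v_{n+j+1}$ are multiples of $v_n$ modulo $p$. So $p\mid\delta_1(n+j)$. The resultant of $f(h)$ and $\delta_1(h+j)$ must therefore vanish. Thus $f(h-j)$ divides $\delta_1(h)$ for every $j\ge1$, which is impossible.

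\smallskip\noindent{\bf Step 3: reduction to a normal form.}
Choose a finite relation $\sum_j\lambda_j\delta_j=1$ in $\Q[h]$. Let $Z_n$ be the matrix with columns $v_n$ and $\sum_j\lambda_j(n)v_{n+j}$. For large $n$ it lies in $\SL_2(\Q)$ and has bounded denominators. The entries of $Z_n^{-1}Z_{n+1}$ are polynomial combinations of shifts of the $\delta_j$. So $Z_{n+1}=Z_nL(n)$ for large $n$, with $L\in\SL_2(\Q[h])$. Let $L_0$ be a representative of the class of $L$ given by Lemma~\ref{normalform}. By \eqref{cocycle}, for large $n$,
\begin{equation}\label{Zn}
Z_n=\gamma L_0^{[n]}P(n),\qquad \gamma\in\GL_2(\Q),\quad P\in\GL_2(\Q[h]).
\end{equation}

Suppose first that $L_0$ is constant or upper triangular. Its eigenvalues $\lambda^{\pm1}$ are constants of degree at most $2$ over $\Q$. Then $v_n=\lambda^nF(n)+\lambda^{-n}G(n)$, where $F$ and $G$ are vectors of polynomials over $\Q(\lambda)$. Since $q_n$ grows at least exponentially, we may assume that $|\lambda|>1$ and $F_2\ne0$. So $\xi=\lim F_1(n)/F_2(n)$ lies in $\Q(\lambda)$. It is quadratic, hence Hurwitzian by Lagrange's theorem.

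Otherwise $L_0^{[n]}=c^nR_{kn}$ for a standard fraction, with value $x$ say. By \eqref{Zn} and Lemma~\ref{value}, $p_n-(\gamma x)q_n\to0$. Thus $\xi=\gamma x$. Equation \eqref{Zn} also shows that $\Delta(R_{kn})$ is bounded. By Theorem~\ref{criterion} and Lemma~\ref{classical}(i), $\xi$ is Hurwitzian.
\end{proof}

\section{Exponential, Bessel and Kummer values}\label{sec:constants}

\subsection{Bessel quotients and the powers of $e$}
For $\nu\in\Q_{>0}$ and $z\in\Q^*$ we have the classical expansion \cite{Pe}
\[
\Theta(\nu,z):=\nu\,\frac{{}_0F_1(;\nu;z)}{{}_0F_1(;\nu+1;z)}=\nu+\cfrac{z}{\nu+1+\cfrac{z}{\nu+2+\cdots}}\ .
\]
This is a standard fraction with matrix $E(h+\nu,z)$. We write $v_p$ for the $p$-adic valuation and $(s)_m=s(s+1)\cdots(s+m-1)$.

\begin{theorem}\label{bessel}
Let $q$ be the denominator of $\nu$, and put $N=1/(q^2z)$. Then $\Theta(\nu,z)$ is Hurwitzian if and only if $N\in\Z$, or $q$ is odd and $2N\in\Z$.
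\end{theorem}

\begin{proof}
Put $t_n=q(\nu+n)\in\Z$ and $J=\diag(q,1)$. Then $E(\nu+n,z)=q^{-1}J^{-1}E(t_n,1/N)J$, and
\[
E(t_n,1/N)\,E(t_{n+1},1/N)=N^{-1}E(t_n,1)\,E(Nt_{n+1},1).
\]
Under either condition, $Nt_{n+1}$ is an integer for all $n$ of one parity. So $\Delta(R_n)$ is bounded, and Theorem~\ref{criterion} applies.

Conversely, suppose that $\Theta(\nu,z)$ is Hurwitzian. By Theorem~\ref{criterion}, $\Delta(R_n^{-1}R_{n+m})$ is bounded uniformly in $n$ and $m$. This matrix has determinant $(-z)^m$. Its upper left entry is $L_m(\nu+n)$, where $L_m$ is the Lommel polynomial
\begin{equation}\label{lommel}
L_m(s)=\sum_{0\le j\le m/2}\binom{m-j}{j}z^j\,(s+j)_{m-2j}.
\end{equation}
The formula follows by induction from $L_m=(s+m-1)L_{m-1}+zL_{m-2}$. For any $Y\in\GL_2(\Q)$, the denominator of $Y_{11}^2/\det Y$ divides $\Delta(Y)$. So for every prime $p$,
\begin{equation}\label{lower}
v_p\bigl(L_m(s)^2/z^m\bigr)\ge-C\qquad(m\ge0,\ s\in\nu+\Z_{\ge0}).
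\end{equation}

\smallskip\noindent{\bf Case 1: $p\mid q$.}
Suppose that $v_p(q^2z)>0$, and take $s=\nu$. The $j$th term of \eqref{lommel} has valuation at least $-m\,v_p(q)+j\,v_p(q^2z)$, with equality for $j=0$. So $v_p(L_m(\nu)^2/z^m)=-m\,v_p(q^2z)$, contradicting \eqref{lower}. Hence $v_p(N)\ge0$.

\smallskip\noindent{\bf Case 2: $p\nmid q$.}
The set $\nu+\Z_{\ge0}$ is dense in $\Z_p$, so \eqref{lower} also holds for $s=1$. Suppose that $v_p(z)\ge2/(p-1)$, and take $m=p^l-1$. For $s=1$, the term $j=0$ of \eqref{lommel} is $m!$. The ratio of the $j$th term to it is
\[
\binom{m-j}{j}\binom{m}{j}^{-1}\frac{z^j}{j!^2}.
\]
Here $\binom mj$ is prime to $p$, and $v_p(j!)\le(j-1)/(p-1)$ for $j\ge1$. So the ratio has positive valuation for $j\ge1$. Therefore $v_p(L_m(1))=v_p(m!)=m/(p-1)-l$, and $v_p(L_m(1)^2/z^m)\le-2l$. This contradicts \eqref{lower} for large $l$. Hence $v_p(N)\ge0$ if $p$ is odd, and $v_p(N)\ge-1$ if $p=2$.

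\smallskip
The two cases together give the stated condition.
\end{proof}

\begin{corollary}\label{main}
Let $r\in\Q^*$.
\begin{enumerate}
\item[(i)] The number $e^r$ is Hurwitzian if and only if $2/r\in\Z$.
\item[(ii)] The number $\tan r$ is Hurwitzian if and only if $1/r\in\Z$.
\end{enumerate}
For every other $r$, no infinite subsequence of the convergents of the number in question has P-recursive numerators and denominators.
\end{corollary}

\begin{proof}
We have $\Theta(\frac12,\frac{r^2}{16})=\frac r4\coth\frac r2$ and $\Theta(\frac12,-\frac{r^2}4)=\frac r2\cot r$. These numbers are equivalent to $e^r$ and $\tan r$ respectively. In both cases $q=2$, and $N$ equals $(2/r)^2$ and $-(1/r)^2$ respectively. Apply Theorem~\ref{bessel}, Lemma~\ref{classical}(i) and Theorem~\ref{precursive}.
\end{proof}

\begin{example}
The numbers $e^3=e\cdot e^2$ and $2\coth2=\coth1+\tanh1$ are not Hurwitzian. So the Hurwitzian numbers are closed neither under multiplication nor under addition, even when the result is irrational.
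\end{example}

\begin{remark}
Part (i) confirms the dividing line in Roy's heuristic \cite{Ro}. The same heuristic does not carry over literally to Bessel functions. The series ${}_0F_1(;1;3)=\sum3^m/m!^2$ converges in no $\Q_p$, and yet $\Theta(1,3)$ is not Hurwitzian.
\end{remark}

\subsection{Kummer quotients}
Our last application uses Theorem~\ref{rigidity} for a system whose matrix is not in $\GL_2(\Q[h])$. The approximations are of the classical Hermite--Pad\'e type.

\begin{theorem}\label{kummer}
Let $0<a<c$ be rational numbers with $c-2a\notin\Z$, and let $z\in\Q^*$. Then ${}_1F_1(a+1;c+1;z)/{}_1F_1(a;c;z)$ is irrational and not Hurwitzian.
\end{theorem}

\begin{proof}
Put $b=c-a$, $s=t(1-t)$, $\omega=t^{a-1}(1-t)^{b-1}e^{zt}$ and $m_j=\int_0^1t^j\omega\,dt$. By Euler's integral, the number in the statement is a nonzero rational multiple of $\xi=-m_1/m_0$.

Define $\mathcal D$ on $\Q[t]$ by $\mathcal Df=\omega^{-1}\frac{d}{dt}(s\omega f)$. Then
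\begin{equation}\label{Dt}
\mathcal Dt^j=(j+a)t^j+(z-j-c)t^{j+1}-zt^{j+2}.
\end{equation}
So each $f\in\Q[t]$ is congruent modulo $\mathcal D\,\Q[t]$ to a unique polynomial $\alpha+\beta t$. Write $[f]=(\alpha,\beta)\tp$. Then $(1,-\xi)[f]=m_0^{-1}\int_0^1f\omega\,dt$.

Let $Y_n$ be the matrix with columns $[s^n]/n!$ and $[ts^n]/n!$. We show that $(Y_n)$ is a system of weight $1$ for $\xi$. Computing $\mathcal D(s^n)$ and $\mathcal D(ts^n)$ gives
\begin{align*}
z[s^{n+1}]&=(c+2n)[ts^n]-(a+n)[s^n],\\
z[ts^{n+1}]&=(b+n)[ts^n]-(c+2n+1)[s^{n+1}].
\end{align*}
Hence $Y_{n+1}=Y_nK(n)$, where $K$ has rational entries of degree at most $1$ and
\[
\det K(h)=-\frac{(h+a)(h+b)}{z^2(h+1)^2}.
\]
Since $Y_0$ is the identity, every $Y_n$ is invertible and $\|Y_n\|\le C^{n+1}n!$. The integral formula gives $\|(1,-\xi)Y_n\|\le C/n!$.

It remains to bound the denominators. Let $\epsilon\in\{0,1\}$ and $\varphi=t^{a+n+\epsilon-1}(1-t)^{b+n-1}$, so that $t^\epsilon s^n=\varphi e^{zt}/\omega$. For $j<n$ we have $\varphi^{(j)}e^{zt}=s\omega f_j$ with $f_j\in\Q[t]$, and $\mathcal Df_j=(\varphi^{(j+1)}+z\varphi^{(j)})e^{zt}/\omega$. Using this $n$ times and then Leibniz's rule, we obtain
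\[
\frac{[t^\epsilon s^n]}{n!}=z^{-n}\sum_{j=0}^n(-1)^j\binom{a+n+\epsilon-1}{j}\binom{b+n-1}{n-j}\bigl[t^{n+\epsilon-j}(1-t)^j\bigr].
\]
If $y\in\Q$ has denominator $q$, the denominator of $\binom yj$ divides $q^{2j}$. By \eqref{Dt}, the denominator of $[t^j]$ divides the $j$th power of a fixed integer. This proves property (b) of Definition~\ref{system}.

So $\xi$ is irrational, and by Theorem~\ref{rigidity}(i) it is not quadratic. Suppose that it is Hurwitzian. Example~\ref{hurwitzsystem} gives a system for $\xi$, of some weight $d$, whose matrix has constant determinant. Apply Theorem~\ref{rigidity}(ii) to this system and $(Y_{dn})$, and take determinants. We get
\[
\prod_{i=0}^{d-1}\frac{(dh+i+a)(dh+i+b)}{(dh+i+1)^2}=\kappa\,\rho(h)^2\,\frac{\det P(h+1)}{\det P(h)},\qquad\kappa\in\Q^*.
\]
Add up the orders of each side at the points of $-a/d+\Z$. On the right the sum is even. On the left, exactly one factor $dh+i+a$ vanishes on this set. No factor $dh+i+b$ does, because $b-a=c-2a\notin\Z$. So the sum on the left is odd, a contradiction.
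\end{proof}

\begin{example}
Take $a=1$, $c=\frac32$ and $z=r^2$ with $r\in\Q^*$. Integrating the derivative of $(1-t)^{1/2}e^{zt}$ over $[0,1]$ gives $zm_1=(z-\frac12)m_0+1$. So $m_1/m_0$ is equivalent to $m_0=2\,{}_1F_1(1;\frac32;r^2)$. Hence the number
\[
e^{r^2}\int_0^re^{-t^2}\,dt=r\,{}_1F_1(1;\tfrac32;r^2)
\]
is not Hurwitzian for any $r\in\Q^*$.
\end{example}

\begin{thebibliography}{GNZ}

\bibitem[An]{An} Y. Andr\'e, \emph{S\'eries Gevrey de type arithm\'etique, I. Th\'eor\`emes de puret\'e et de dualit\'e}, Ann. of Math. \textbf{151} (2000), 705--740.

\bibitem[Ca]{Ca} F. Carlson, \emph{\"Uber Potenzreihen mit ganzzahligen Koeffizienten}, Math. Z. \textbf{9} (1921), 1--13.

\bibitem[CC]{CC} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. \textbf{1135}, Springer, 1985, 9--51.

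\bibitem[Co]{Co} P. M. Cohn, \emph{On the structure of the $\GL_2$ of a ring}, Publ. Math. IH\'ES \textbf{30} (1966), 5--53.

\bibitem[Ga]{Ga} S. Garoufalidis, \emph{$G$-functions and multisum versus holonomic sequences}, Adv. Math. \textbf{220} (2009), 1945--1955.

\bibitem[GNZ]{GNZ} D. Grantcharov, K. Nguyen and K. Zhao, \emph{A family of simple $U(\mathfrak h)$-free modules of rank 2 over $\mathfrak{sl}(2)$}, arXiv:2601.21197.

\bibitem[HW]{HW} G. H. Hardy and E. M. Wright, \emph{An Introduction to the Theory of Numbers}, 5th ed., Oxford University Press, 1979.

\bibitem[He]{He} G. Hetyei, \emph{Hurwitzian continued fractions containing a repeated constant and an arithmetic progression}, arXiv:1211.2494.

\bibitem[Hu]{Hu} A. Hurwitz, \emph{\"Uber die Kettenbr\"uche, deren Teilnenner arithmetische Reihen bilden}, Vierteljahrsschr. Naturforsch. Ges. Z\"urich \textbf{41} (1896), 34--64.

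\bibitem[Ka]{Ka} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

\bibitem[Le]{Le} D. H. Lehmer, \emph{Continued fractions containing arithmetic progressions}, Scripta Math. \textbf{29} (1973), 17--24.

\bibitem[LS]{LS} H. W. Lenstra, Jr. and J. O. Shallit, \emph{Continued fractions and linear recurrences}, Math. Comp. \textbf{61} (1993), 351--354.

\bibitem[Ma]{Ma} K. Matthews, \emph{Finding the continued fraction of $e^{l/m}$}, online note, quoted in entry A058282 of the On-Line Encyclopedia of Integer Sequences.

\bibitem[Mc]{Mc} J. Mc Laughlin, \emph{Some new families of Tasoevian- and Hurwitzian continued fractions}, arXiv:1901.04839.

\bibitem[Pe]{Pe} O. Perron, \emph{Die Lehre von den Kettenbr\"uchen}, I and II, 3rd ed., Teubner, 1954 and 1957.

\bibitem[Ra]{Ra} T. Raz et al., \emph{From Euler to AI: unifying formulas for mathematical constants}, arXiv:2502.17533.

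\bibitem[Ro]{Ro} D. Roy, \emph{Simultaneous approximation to values of the exponential function over the adeles}, arXiv:1905.01678.

\bibitem[St]{St} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol. 2, Cambridge University Press, 1999.

\end{thebibliography}

\end{document}
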